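\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.75]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\bG}{\mathbf G}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Gal}{\operatorname{Gal}}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title{Arithmeticity of the adelic images\\ of geometric Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be finitely generated over an algebraically closed field of characteristic $p>0$. We construct a dense subgroup $\Gamma$ of $\Gal(K)$ that acts on the $\ell$-adic cohomology of every smooth proper $K$-scheme through an arithmetic group, with integral characteristic polynomials independent of $\ell\ne p$. The joint image of $\Gal(K)$ over all $\ell$ is therefore exactly the closure of an arithmetic group, and no extension of $K$ is needed. This sharpens the almost independence theorem of B\"ockle, Gajda and Petersen, and it shows that the failure of independence obeys a reciprocity law. There is an analogue over finitely generated extensions of $\F_p$, where almost independence is false.
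\end{abstract}

\section{Introduction}

A family $(\psi_\ell)$ of continuous homomorphisms on a profinite group $\Pi$ is \emph{independent}, in the terminology of Serre \cite{Se}, if $\Pi$ maps onto $\prod_\ell\psi_\ell(\Pi)$. It is \emph{almost independent} if its restriction to some open subgroup is independent. Let $K$ be a field of characteristic $p$, let $L$ be the set of primes $\ell\neq p$, and let $X$ be a separated $K$-scheme of finite type. We write $\rho^{(q)}_{\ell,X}$ and $\rho^{(q)}_{\ell,X,c}$ for the representations of $\Gal(K)$ on $H^q(X_{\widetilde K},\Q_\ell)$ and $H^q_c(X_{\widetilde K},\Q_\ell)$. After work of Serre \cite{Se} and Gajda--Petersen \cite{GP} in characteristic zero, the following was proved by B\"ockle, Gajda and Petersen \cite{BGP} and by Cadoret and Tamagawa \cite{CT}.

\begin{thm}\label{old}
If $K$ is finitely generated over an algebraically closed field $k$, then the families $(\rho^{(q)}_{\ell,X})_{\ell\in L}$ and $(\rho^{(q)}_{\ell,X,c})_{\ell\in L}$ are almost independent.
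\end{thm}

For smooth proper $X$ the individual factors have since been determined. Cadoret, Hui and Tamagawa \cite{CHT} proved that, over a finite extension of $K$ and for large $\ell$, the preimage of the $\ell$-adic image in the simply connected cover of its Zariski closure is hyperspecial. B\"ockle, Gajda and Petersen \cite{BGP2} treated adelic openness for general compatible systems. Chin \cite{Ch} and Drinfeld \cite{Dr} showed that the Zariski closures are independent of $\ell$ over algebraically closed coefficient fields. For connected monodromy over a finite field, Hui \cite{Hui} constructed a common $\Q$-form $G$ and a homomorphism to $G(\A)$, where $\A$ is the restricted product of the $\Q_\ell$, $\ell\in L$.

These results do not say how the factors are tied together over $K$ itself. For example, adjoin any $g\in\prod_\ell\mathrm{PGL}_2(\Z_\ell)$ to the image of $\prod_\ell\mathrm{SL}_2(\Z_\ell)$. The resulting group has all the properties just listed, while the set of $\ell$ at which $\det g_\ell$ is not a square is arbitrary. For $k=\C$ that set has to be described by a Legendre symbol, because topological monodromy supplies a dense subgroup of rational matrices. Our main result provides such a subgroup in positive characteristic, for all $X$ at once.

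\begin{thm}\label{main}
Let $K$ be finitely generated over an algebraically closed field of characteristic $p>0$. There is a dense subgroup $\Gamma\subset\Gal(K)$ such that the following hold for every smooth proper $K$-scheme $X$ and every $q$.
\begin{enumerate}
\item For $\sigma\in\Gamma$, the characteristic polynomial of $\rho^{(q)}_{\ell,X}(\sigma)$ lies in $\Z[t]$ and is independent of $\ell\in L$.
\item There are a semisimple $\Q$-group $G_X$, possibly disconnected, and isomorphisms of $G_X\otimes\Q_\ell$ with the Zariski closure of $\rho^{(q)}_{\ell,X}(\Gal(K))$ for all $\ell\in L$, under which the joint image of $\Gamma$ is an arithmetic subgroup $\Gamma_X\subset G_X(\Q)$. In particular, the joint image of $\Gal(K)$ equals the closure of $\Gamma_X$ in $G_X(\A)$.
\end{enumerate}
\end{thm}

This determines the extension needed in Theorem \ref{old}, apart from finitely many primes. Let $(\psi_\ell)$ be one of the two families there. Let $K_\ell$ be the fixed field of $\ker\psi_\ell$, and put
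\[
D_\ell=K_\ell\cap\prod_{\ell'\ne\ell}K_{\ell'}.
\]

\begin{thm}\label{rec}
Let $K$ be as in Theorem \ref{main}, and let $X/K$ be separated of finite type. There is a finite set $\Sigma\subset L$ with the following properties.
\begin{enumerate}
\item The field $K^{\rm ind}=\prod_{\ell\notin\Sigma}D_\ell$ is finite over $K$, and $(\psi_\ell)_{\ell\notin\Sigma}$ is independent over $K^{\rm ind}$. Every finite extension over which all but finitely many $\psi_\ell$ are independent contains $K^{\rm ind}$.
\item Suppose $X$ is smooth and proper. Let $K^{\rm conn}$ be the field cut out by $\Gal(K)\to\pi_0(G_X)$, let $Z$ be the kernel of the simply connected cover of $G_X^\circ$, and consider the spinor norms
\[
\theta_\ell\colon\Gal(K^{\rm conn})\to G_X^\circ(\Q_\ell)\to H^1(\Q_\ell,Z).
\]
The image of $(\theta_\ell)_{\ell\in L}$ is the localization of a finite subgroup of $H^1(\Q,Z)$. For $\ell\notin\Sigma$, the field $D_\ell$ is the fixed field of $\ker\theta_\ell$, and it depends only on the Frobenius class of $\ell$ in a fixed Galois number field.
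\end{enumerate}
\end{thm}

Part (a) is a formal consequence of almost independence; the new assertion is the reciprocity law (b). Our method also applies over finite constant fields, where the cyclotomic characters prevent almost independence.

\begin{thm}\label{finite}
Let $K$ be finitely generated over $\F_p$. The Weil group $W\subset\Gal(K)$ has a subgroup $\Gamma$ that meets every coset of $\Gal(K\overline{\F}_p)$ in $W$ densely and has the following property. For all smooth proper $X/K$, all $q$ and all $\sigma\in\Gamma$, the characteristic polynomial of $\rho^{(q)}_{\ell,X}(\sigma)$ lies in $\Z[1/p][t]$ and is independent of $\ell\in L$.
\end{thm}

The prototype is Igusa's theorem \cite{Ig} on the generic elliptic curve over $\F_p(j)$. The adelic image found there is the closure of the group generated by $\Gamma_0(p)$ and the Fricke matrix of level $p$.

We use the theorems of \cite{CHT} and \cite{Dr} as input, so we do not offer a new proof of Theorem \ref{old}. The argument has three parts.

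(i) We enlarge the monodromy groups until their neutral components are simply connected, as in \cite[\S3]{Dr}. This moves the obstruction to approximation into the group of components.

(ii) We descend the enlarged groups to $\Q$ so that every component has a rational point and strong approximation holds. The idea of gluing local forms by leaving the place $p$ free is taken from \cite{Hui}.

(iii) We approximate in all these groups simultaneously, one factor at a time. A specialization lemma allows this even when there are uncountably many factors.

Section \ref{groups} sets up the group theory. Part (ii) occupies Section \ref{descent}, part (i) Section \ref{fund}, and part (iii) Section \ref{atoms}. The theorems are deduced in Section \ref{proofs}, which ends with the limits of the result.

\section{Notation}

From now on $p>0$, the field $k$ is algebraically closed or finite, and $K=k(V)$. Here $V$ is a geometrically integral variety over a finitely generated subfield $k_0\subset k$, with $k_0=k$ if $k$ is finite. Put $\Delta=\Gal(K\widetilde k)$. Let $\deg\colon\Gal(K)\to\Gal(\F_p)=\widehat\Z$ be the natural map, and let $W=\deg^{-1}(\Z)$. For algebraically closed $k$ we have $\deg=0$ and $\Delta=W=\Gal(K)$.

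Fix a transcendence basis $B$ of $k/k_0$. For $S\subset B$, let $k_S$ be the algebraic closure of $k_0(S)$ in $k$, and let $K_S=k_S(V)$. If $S$ is finite, then $K_S$ is countable. Every $K$-scheme of finite type is defined over some $K_S$ with $S$ finite.

For smooth proper $Y/K$, let $\rho_{\ell,Y}=\bigoplus_q\rho^{(q)}_{\ell,Y}$ and $\rho_Y=(\rho_{\ell,Y})_{\ell\in L}$. The Zariski closure of $\rho_{\ell,Y}(\Delta)$ is semisimple by Deligne \cite[1.3.9, 3.4.13]{De}; see also \cite[Fact 3.3]{CHT}.

We fix $\Qb\subset\C$, embeddings $\Qb\subset\Qb_\ell$, and a prime $\ell_0\in L$. Semisimple groups need not be connected. Such a group $G$ has finitely many normal subgroups, and its finite normal subgroups centralize $G^\circ$. \emph{Strict} conjugacy means conjugacy under $G^\circ$, over an algebraically closed field.

\section{Preliminaries from group theory}\label{groups}

\begin{lem}\label{jordan}
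Let $\Gal(\Q)$ act continuously on a finite set. A point fixed by the chosen decomposition group at every $\ell\in L$ is fixed by $\Gal(\Q)$. In particular, an element of $\Qb$ that lies in $\Q_\ell$ for all $\ell\in L$ is rational.
\end{lem}

\begin{proof}
By Chebotarev's theorem, the conjugates of the stabilizer cover the finite group through which $\Gal(\Q)$ acts. The conjugates of a proper subgroup never do.
\end{proof}

We use the following standard facts (cf.\ \cite{PR,Ti}). A compact Zariski dense subgroup of the $\Q_\ell$-points of a semisimple group is open, and so is its closed commutator subgroup. Let $\mathcal S$ be a simply connected semisimple group scheme over $\Z_\ell$. The \emph{hyperspecial} group $\mathcal S(\Z_\ell)$ is maximal compact, and it decomposes along the direct factors of $\mathcal S_{\Q_\ell}$. Its normalizer in $\mathcal S^{\rm ad}(\Q_\ell)$ is $\mathcal S^{\rm ad}(\Z_\ell)$. For $\ell\ge5$ it is topologically perfect and generated by its pro-$\ell$ subgroups. Its composition factors are then of Lie type in characteristic $\ell$, cyclic of order $\ell$, or cyclic of order dividing that of the center of $\mathcal S$.

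\begin{lem}\label{product}
Let $P_\ell$, $\ell\in L$, be compact $\ell$-adic Lie groups. Suppose that almost all $P_\ell$ are, modulo a normal pro-$\ell$ subgroup, quotients of hyperspecial subgroups of simply connected groups of bounded dimension. Then every closed subgroup $P\subset\prod P_\ell$ that maps onto each factor is open.
\end{lem}

\begin{proof}
For large $\ell$, the finite simple quotients of $P_\ell$ are $\Z/\ell$ or of Lie type in characteristic $\ell$. Simple groups of Lie type in distinct characteristics $\ge5$ are not isomorphic \cite[Thm.\ 5]{Se}. So there is a finite set $\Sigma$ such that, for $\ell\notin\Sigma$, no simple quotient of $P_\ell$ is a composition factor of any $P_{\ell'}$ with $\ell'\ne\ell$. Goursat's lemma gives $P_\ell\subset P$ for these $\ell$.

It remains to treat the finite product over $\Sigma$. There an open subgroup of the image of $P$ lies in a product of pro-$\ell$ groups for distinct $\ell$, so it is the product of its projections.
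\end{proof}

\begin{defi}
A \emph{system} is a semisimple $\Qb$-group $G$ with $G^\circ$ simply connected, together with continuous homomorphisms $\rho_\ell\colon\Gal(K)\to G(\Qb_\ell)$, $\ell\in L$, with Zariski dense images, such that:
\begin{enumerate}
\item[(S1)] the induced map $\Gal(K)\to\pi_0(G)$ is independent of $\ell$;
\item[(S2)] $\rho_\ell$ takes values in $G_\ell(\Q_\ell)$ for a $\Q_\ell$-form $G_\ell$ of $G$, necessarily unique;
\item[(S3)] for some smooth proper $Y/K$, all the groups $\rho_\ell(\Delta\cap\ker\rho_{\ell,Y})$ are finite.
\end{enumerate}
We call the system \emph{subordinate} to $Y$, and we write $\rho=(\rho_\ell)$ and $\Delta^\circ=\ker(\Delta\to\pi_0(G))$.
\end{defi}

A normal subgroup of $G$ is \emph{rational} if it is defined over $\Q_\ell$ in every $G_\ell$. The quotient by a rational connected normal subgroup is a system subordinate to the same $Y$.

A system $(G',\rho')$ \emph{dominates} $(G,\rho)$ if there is a surjection $\varphi\colon G'\to G$ such that $\varphi\rho'_\ell$ is strictly conjugate to $\rho_\ell$ for all $\ell$.

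A system \emph{expresses} a smooth proper scheme $X$ if for each $q$ there are representations $r_j$ of $G$ and algebraic numbers $\alpha_j$, units outside $p$, such that
\begin{equation}\label{express}
\rho^{(q)}_{\ell,X}\quad\text{and}\quad\bigoplus_j\alpha_j^{\deg}\otimes(r_j\circ\rho_\ell)
\end{equation}
have the same character for every $\ell\in L$. Their restrictions to $\Delta$ are semisimple, and hence isomorphic over $\Qb_\ell$.

\begin{defi}
A \emph{model} of a system is a $\Q$-form of $G$, together with strict conjugates of the $\rho_\ell$, such that:
\begin{enumerate}
\item[(M1)] $\rho_\ell$ takes values in $G(\Q_\ell)$ for all $\ell$, and in $G(\Z_\ell)$ for almost all $\ell$;
\item[(M2)] every geometric component of $G$ contains a $\Q$-point;
\item[(M3)] no $\Q$-simple factor of $G^\circ$ has a compact group of real points.
\end{enumerate}
\end{defi}

\begin{lem}\label{open}
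In any system, $\rho_\ell(\Delta^\circ)$ is open in $G_\ell^\circ(\Q_\ell)$ for all $\ell$ and hyperspecial for almost all $\ell$. Moreover $\rho(\Delta^\circ)$ is open in $\prod\rho_\ell(\Delta^\circ)$. In a model, $\rho(\Delta^\circ)$ is open in $G^\circ(\A)$.
\end{lem}

\begin{proof}
The Zariski closure of $\rho_\ell(\Delta)$ is normal with abelian quotient. It therefore contains $G_\ell^\circ$, which gives the first assertion.

Let $Y$ be as in (S3). Let $M_\ell$ be the Zariski closure of $\rho_{\ell,Y}(\Delta)$, and let $\widetilde M_\ell$ be the simply connected cover of $M_\ell^\circ$. The image of $\Delta$ in $M_\ell\times G_\ell$ is open in its Zariski closure, so by (S3) that closure is finite over $M_\ell$. We obtain a projection $\pi\colon\widetilde M_\ell\to G_\ell^\circ$ onto a direct factor. If $\sigma\in\Delta^\circ$ and $x\in\widetilde M_\ell(\Q_\ell)$ have the same image in $M_\ell$, then $\rho_\ell(\sigma)\pi(x)^{-1}$ is central in $G_\ell^\circ$.

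By \cite[Thms.\ 1.1, 1.2]{CHT}, the preimage $\mathcal K_\ell$ of $\rho_{\ell,Y}(\Delta)$ in $\widetilde M_\ell(\Q_\ell)$ is hyperspecial for almost all $\ell$. (It is stated there for an open subgroup of $\Delta$; maximal compactness gives it for $\Delta$.) For large $\ell$, the image of $\mathcal K_\ell$ lies in $\rho_{\ell,Y}(\Delta^\circ)$, since $\mathcal K_\ell$ is generated by pro-$\ell$ groups. Taking commutators gives $\pi(\mathcal K_\ell)\subset\rho_\ell(\Delta^\circ)$, and equality follows from maximality.

Lemma \ref{product} now gives openness in the product. In a model, maximality also forces $\rho_\ell(\Delta^\circ)=G^\circ(\Z_\ell)$ for almost all $\ell$.
\end{proof}

\section{A criterion for the existence of models}\label{descent}

Let $G$ be a semisimple $\Qb$-group, and let $J$ be the image of $G^\circ$ in $\operatorname{Aut}(G)$. An \emph{outer action} on $G$ is a group $\cE$ of semilinear automorphisms that is an extension
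\[
1\to J(\Qb)\to\cE\to\Gal(\Q)\to1,
\]
acts trivially on $\pi_0(G)$, and contains the Galois action of a form of $G$ over some number field. A form over $F=\Q$, $\Q_\ell$ or $\R$ is \emph{admissible} if its Galois action agrees with that given by $\cE$ modulo $J(\overline F)$.

\begin{prop}\label{criterion}
Let $(G,\rho)$ be a system. Suppose $G$ has an outer action for which all the $G_\ell$ and the compact real form are admissible. Then the system has a model.
\end{prop}

\begin{proof}
\emph{Step 1: an admissible $\Q$-form exists.} The extension $\cE$ defines a class in the nonabelian $H^2$ of a $\Q$-kernel on the connected semisimple group $J$. By Borovoi \cite[Prop.\ 6.5]{Bo}, such a class is neutral if it is neutral at the real place. The compact form ensures this. A continuous splitting of $\cE$ gives the required form by Galois descent.

\smallskip
\emph{Step 2: for any admissible $\Q$-form and almost all $\ell$, a strict conjugate of $\rho_\ell$ takes values in $G(\Z_\ell)$.} Spread out $G$ and $J$ to smooth group schemes $\cG$ and $\mathcal J$. Take $\ell$ so large that over $\Z_\ell$ the group $\cG^\circ$ is semisimple with \'etale center and $\cG/\cG^\circ$ is constant. By Lemma \ref{open}, we may also assume that $\rho_\ell(\Delta^\circ)=\mathcal H(\Z_\ell)$ for a semisimple model $\mathcal H$ of $G_\ell^\circ$. Let $O$ be the ring of integers of $\Q_\ell^{\rm nr}$.

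By admissibility, the identity of $G^\circ_{\Qb_\ell}$ defines a $\Q_\ell$-point of the finite \'etale scheme $\operatorname{Isom}(\mathcal H,\cG^\circ)/\cG^{\circ,\rm ad}$, hence a $\Z_\ell$-point. The torsor above it is trivial by Lang's theorem and Hensel's lemma. After a strict conjugation we may therefore assume $\mathcal H=\cG^\circ$. The Galois actions of $G_\ell$ and $G_{\Q_\ell}$ now agree on $G^\circ$, so they differ by a cocycle $z$ with values in the center of $J$.

Let $g\in\rho_\ell(\Gal(K))$. By Lang's theorem there is $g_0\in\cG(\Z_\ell)$ in the same component. Conjugation by $g_0^{-1}g\in G^\circ(\Qb_\ell)$ is a $\Q_\ell$-automorphism of $G^\circ$ preserving $\cG^\circ(\Z_\ell)$, so it lies in $\cG^{\circ,\rm ad}(\Z_\ell)$. As the center is \'etale, $g\in\cG(O)$.

Thus inertia fixes the Zariski dense set $\rho_\ell(\Gal(K))$ pointwise under both Galois actions, and $z$ is unramified. By Lang's theorem, $z$ is the coboundary of an element of $\mathcal J(O)$, which lifts to $\cG^\circ(O)$. Conjugation by this lift puts the image of $\rho_\ell$ in $\cG(O)\cap G(\Q_\ell)=\cG(\Z_\ell)$.

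\smallskip
\emph{Step 3: the real form.} Choose a pinning of $G^\circ_\C$. Its stabilizer $\Phi\subset G(\C)$ is finite and meets every component. The sum $\mu$ of the positive coroots commutes with $\Phi$. Choose a maximal compact subgroup containing $\Phi\cdot\mu(S^1)$, and let $c$ be the corresponding conjugation. It is admissible, because maximal compact subgroups are strictly conjugate.

Put $h=\mu(\sqrt{-1})$. Then $c(h)=h$, and $h^2$ is central in $G=G^\circ\Phi$. So $\operatorname{Ad}(h)\circ c$ defines an admissible real form. It fixes $\Phi$ pointwise, and hence every component has a real point. Every simple root takes the value $-1$ on $h$. The Cartan involution $\operatorname{Ad}(h)$ is therefore nontrivial on each simple factor, and no factor is compact.

\smallskip
\emph{Step 4: gluing.} Fix an admissible $\Q$-form. The $G_\ell$ and the real form of Step 3 define classes in $H^1(\Q_v,J)$ for all $v\ne p$. Almost all of them are trivial by Step 2. Kottwitz \cite[Thm.\ 1.2, Prop.\ 2.6]{Ko} gives an exact sequence
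\[
H^1(\Q,J)\to\bigoplus_vH^1(\Q_v,J)\to\pi_1(J)_{\Gal(\Q)}
\]
and identifies $H^1(\Q_p,J)$ with $\pi_1(J)_{\Gal(\Q_p)}$, where $\pi_1(J)$ is the finite algebraic fundamental group. The term at $p$ surjects onto the last group. Hence our local classes come from a global one.

Twist by this class. Then (M3) holds, and so does (M1), by Step 2 applied to the new form. Each component is a torsor under the simply connected group $G^\circ$ and has a real point. It has a rational point by the Hasse principle \cite[Thm.\ 6.6]{PR}. This is (M2).
\end{proof}

\section{Fundamental groups: companions and outer actions}\label{fund}

Let $U$ be a smooth connected $\F_p$-variety, $\bG$ a semisimple $\Qb$-group, and $\lambda\nmid p$ a finite place of $\Qb$. Let $\varrho\colon\pi_1(U)\to\bG(\Qb_\lambda)$ be continuous with Zariski dense image. Write $[\bG]$ for the affine quotient of $\bG$ by strict conjugation. The \emph{Frobenius classes} are the images in $[\bG]$ of the positive powers of Frobenius elements. They are Zariski dense. We use the following results.

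\begin{enumerate}
\item[(D1)] The Frobenius classes lie in $[\bG](\Qb)$. For each finite $\lambda'\nmid p$ there is a homomorphism to $\bG(\Qb_{\lambda'})$, with Zariski dense image, that gives each Frobenius element the same class \cite[\S1.3, Thm.\ 1.4.1]{Dr}. We call it a \emph{companion}.
\item[(D2)] If $\bG^\circ$ is simply connected, an automorphism of $\bG$ acting trivially on $[\bG]$ is a strict conjugation. This holds over any algebraically closed field of characteristic zero \cite[\S2]{Dr}.
\item[(D3)] Over such a field, semisimple groups descend to $\Qb$, and so do their homomorphisms up to strict conjugacy \cite[\S\S2.2, 2.3]{Dr}.
\item[(D4)] In any representation of $\bG$, the Frobenius eigenvalues have complex absolute value $1$ and the Frobenius traces generate a number field \cite[Prop.\ VII.7]{La}, \cite[Thms.\ 1.6, 3.1]{De2}.
\end{enumerate}

By Chebotarev's theorem and the theory of characters, two companions at the same place differ by an automorphism of $\bG$. If $\bG^\circ$ is simply connected, they are strictly conjugate by (D2).

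\begin{prop}\label{supply}
There is a class $\fS$ of systems with the following properties.
\begin{enumerate}
\item If $X$ is smooth and proper over $K_S$, then some member of $\fS$ expresses $X$, is subordinate to $X$, and factors through $\Gal(K_S)$.
\item Any two members are dominated by a third.
\item Every quotient of a member by a rational connected normal subgroup has a model.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: enlarging the monodromy.} Let $k_0\subset k_1\subset k$ with $k_1$ finitely generated. Let $U$ be a smooth $\F_p$-variety with function field $k_1(V)$, and let $Y/K$ come from a smooth proper $U$-scheme. Its cohomology in each degree is a compatible system with integral Frobenius polynomials \cite[3.3.9]{De}.

By \cite[1.3.4, 1.3.12]{De}, the irreducible subquotients of this cohomology over $\Qb_{\ell_0}$ have the form $\alpha_j^{\deg}\otimes\mathcal W_j$, where $\mathcal W_j$ has determinant of finite order and a semisimple monodromy group. Taking determinants shows that the $\alpha_j$ are algebraic, and units outside $p$.

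Start with any Zariski dense $\varrho\colon\pi_1(U)\to\bG(\Qb_{\ell_0})$, with $\bG$ semisimple, such that $\mathcal W_j=r_j\circ\varrho$ for representations $r_j$. The image of $\Gal(K)$ in $\pi_1(U)$ is normal. Let $H\subset\bG$ be its Zariski closure. By adjoining further homomorphisms to $\varrho$, we arrange that:
\begin{enumerate}
\item[(1)] $\bG^\circ$ is simply connected;
\item[(2)] some faithful representation of $\bG$ has rational Frobenius traces;
\item[(3)] $H\cap\bG^\circ=H^\circ$.
\end{enumerate}

For (1), note that $\varrho$ is defined over a finite extension of $\Q_{\ell_0}$, where isogenies are local isomorphisms. On an open normal subgroup, $\varrho$ thus lifts to the simply connected cover of $\bG^\circ$. Compose the lift with a faithful representation, induce to $\pi_1(U)$, and adjoin the result. Two lifts agree on an open subgroup, so the new neutral component is the simply connected cover.

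For (2), take a faithful representation and let $F$ be its trace field, which is a number field by (D4). For $\tau\in\Gal(\Q)$, transport of structure gives a homomorphism $\tau\varrho$ to $\tau\bG$. Adjoin the $\ell_0$-adic companions of these, for $\tau$ representing the embeddings of $F$. The sum of the conjugate representations is faithful and has rational traces. Property (1) persists in a subdirect product.

For (3), adjoin the regular representation of a finite quotient of $\pi_1(U)$ through which $\Gal(K)\to\pi_0(H)$ factors.

\smallskip
\emph{Step 2: the outer action.} Let $\cE$ be the group of semilinear automorphisms of $\bG$ that fix every Frobenius class. It acts trivially on $\pi_0(\bG)$, and its linear elements form $J(\Qb)$ by (D2).

Given $\tau$, compare $\tau\varrho$ with the companion of $\varrho$ at the same place. By (2) they have faithful representations with the same character. By (D3) we obtain an isomorphism $\tau\bG\cong\bG$ over $\Qb$ that matches Frobenius classes. So $\cE\to\Gal(\Q)$ is surjective.

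The group $\operatorname{Aut}(\bG)/J$ is finite. By (D2) there are finitely many Frobenius classes such that only the trivial element of this group fixes them all. Choose a form of $\bG$ over a number field for which these classes are rational. Its Galois action then lies in $\cE$. Thus $\cE$ is an outer action.

Let $\varrho_\ell$ be the companion at the chosen place above $\ell$. By (2), a multiple of a faithful representation of $\varrho_\ell$ is realizable over $\Q_\ell$. This yields a $\Q_\ell$-form $\bG_\ell$ whose rational points contain the image. Its Galois action fixes the Frobenius classes, so it is admissible by (D2).

By (D4), every Frobenius class is represented over $\C$ by a semisimple element of a compact subgroup. After strict conjugation this element lies in a fixed maximal compact subgroup. The conjugation of the compact form therefore fixes all Frobenius classes, and this form is admissible too.

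\smallskip
\emph{Step 3: restriction to $\Gal(K)$.} We claim that $H$ is the Zariski closure of $\varrho_\ell(\Gal(K))$ for every $\ell$. For finite $k$ this is clear. Otherwise, a representation $r$ of $\bG$ is trivial on that closure exactly when $r\circ\varrho_\ell$ comes from $\Gal(k_1)$. In that case it is unramified on some smooth model $T$ of $k_1$, as one sees from an \'etale quasi-section of $U\dashrightarrow T$. By (D1) on $T$, its companions also come from $\Gal(k_1)$. A normal subgroup is determined by the representations trivial on it, and the claim follows.

Write $\bG^\circ=H^\circ\times H'$. The connected group $H'$ centralizes $H$, because commutators lie in the finite group $H\cap H'$. Strict conjugations of $\bG$ therefore restrict to strict conjugations of $H$. By Lemma \ref{jordan}, $\cE$ preserves $H$. By (3) we have $\pi_0(H)\subset\pi_0(\bG)$. So $\cE$ induces an outer action on $H$, and (S1) and (S2) hold for $H$.

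Let $N$ be the neutral component of the kernel of $\bigoplus r_j$ on $H$. By Chebotarev's theorem, (\ref{express}) holds for $Y$ at all $\ell$. The Zariski closure of $\varrho_\ell(\Delta)$ contains $H^\circ$ and acts $\Q_\ell$-rationally on the cohomology of $Y$, with a kernel whose neutral component is $N$. Hence $N$ is rational, and $H/N$ is a system that expresses $Y$ and is subordinate to $Y$. Let $\fS$ consist of all systems obtained in this way.

\smallskip
\emph{Step 4: the three properties.} For (a), take $Y=X$ and $k_1\subset k_S$.

For (c), Lemma \ref{jordan} shows that the outer action on $H$ descends to the quotient in question. Its $\Q_\ell$-forms and its compact form are admissible, so Proposition \ref{criterion} applies.

For (b), let the members come from $(U_i,Y_i,\bG_i,\varrho_i)$, $i=1,2$. Perform the construction with $U$ dominating both $U_i$, with $Y=Y_1\sqcup Y_2$, and with a $\varrho$ through which both $\varrho_i$ factor. The image of $\pi_1(U)$ in $\pi_1(U_i)$ is open. The pullbacks of the $\varrho_{i,\ell}$ are therefore Zariski dense in a single open subgroup $\bG_i'\subset\bG_i$, and they are companions of each other.

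By (D3) and the uniqueness of companions, there is a surjection $\varphi_i\colon\bG\to\bG_i'$ with $\varphi_i\varrho_\ell$ strictly conjugate to $\varrho_{i,\ell}$ for all $\ell$. It maps $H$ onto $H_i$. It maps $N$ into $N_i$, because $N$ acts trivially on the cohomology of $Y_i$. So $H/N$ dominates $H_i/N_i$.
\end{proof}

\section{Reduction to one factor at a time}\label{atoms}

The neutral component of a system $G$ is the direct product of its minimal nontrivial rational connected normal subgroups $G_1,\dots,G_m$, which we call its \emph{factors}. The systems $G/\prod_{i\ne j}G_i$ are its \emph{constituents}. An \emph{atom} is a constituent of a member of $\fS$. By Proposition \ref{supply}, atoms have models, and finitely many atoms and members are always dominated by one member.

If $\varphi\colon G'\to G$ is a domination, then for each $\ell$ a strict conjugate of $\varphi$ is defined over $\Q_\ell$. So $\varphi$ kills some factors of $G'$ and maps the others isomorphically onto the factors of $G$. Call two atoms \emph{equivalent} if the kernels of their homomorphisms $\rho_{\ell_0}$ are commensurable. By Lemma \ref{open}, two atoms dominated by $G'$ are equivalent exactly when they receive the same factor of $G'$.

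Let $(G,\rho)$ be a model of an atom. A closed normal subgroup $N\subset\Gal(K)$ is \emph{large} for $G$ if $\rho(N)$ contains an open subgroup of $G^\circ(\A)$. By Lemma \ref{open}, this holds whenever $N$ is open in $\Delta$.

\begin{lem}\label{large}
\begin{enumerate}
\item The intersection of two large subgroups is large.
\item Let $(H,\eta)$ be an atom or a member of $\fS$. If no constituent of $H$ is equivalent to $G$, then $\ker\eta$ is large.
\end{enumerate}
\end{lem}

\begin{proof}
The closed commutator subgroup of a compact open subgroup of $G^\circ(\A)$ is open, since $G^\circ(\Z_\ell)$ is perfect for almost all $\ell$. As $[N_1,N_2]\subset N_1\cap N_2$, this gives (a).

For (b), let $(G',\rho')$ dominate $G$ and $H$. The factor $G'_j$ that maps isomorphically to $G^\circ$ is killed in $H$. By Lemma \ref{open}, $\rho'(\Delta)$ contains a product $\prod O_\ell$, where $O_\ell\subset G'_{j,\ell}(\Q_\ell)$ is open for all $\ell$ and hyperspecial for almost all $\ell$. The preimage of this product in $\Delta$ lies in $\ker\eta$. Its image under $\rho$ is a product of open subgroups, almost all hyperspecial and contained in $G^\circ(\Z_\ell)$. This image is open in $G^\circ(\A)$.
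\end{proof}

For $s\in B$, let $N_s$ be the kernel of $\Gal(K)\to\Gal(K_{B\smallsetminus\{s\}})$. These groups occur only when $k$ is algebraically closed.

\begin{lem}\label{special}
Let $S\subset B$ be finite, let $s\in S$, and let $Y/K_S$ be smooth and proper. There is a smooth proper $Y'/K_{S\smallsetminus\{s\}}$ such that $\ker\rho_{Y'}\subset N_s\cdot\ker\rho_Y$ in $\Gal(K)$.
\end{lem}

\begin{proof}
Put $k''=k_{S\smallsetminus\{s\}}$, $k'=k_{B\smallsetminus\{s\}}$, $K''=k''(V)$ and $K'=k'(V)$. Choose a smooth $k''$-curve $T$ with $k''(s)\subset k''(T)\subset k_S$ such that $Y$ comes from a smooth proper scheme $\mathcal Y$ over a dense open subset $\mathcal T\subset T_{K''}$. Choose $t\in T(k'')$ lying in $\mathcal T$, and put $Y'=\mathcal Y_t$.

The fixed field of $N_s\cdot\ker\rho_Y$ is generated over $K$ by finite Galois extensions $F/K'$ that are fixed by $\ker\rho_Y$. Take such an $F$. Since $k$ is an algebraic closure of $k'(T)$, there is a finite cover $T'\to T_{k'}$ of smooth curves such that $F$ lies in the extension of $K'(T')$ cut out by the cohomology of $\mathcal Y$.

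Let $\mathcal T'\subset T'_{K'}$ be the preimage of $\mathcal T$. Any element of $\pi_1(\mathcal T')$ acting trivially on this cohomology fixes $F$. A point of $T'(k')$ above $t$ gives a section $\Gal(K')\to\pi_1(\mathcal T')$, along which the cohomology is that of $Y'$. Hence $\ker\rho_{Y'}$ fixes $F$.
\end{proof}

For each finite $S\subset B$ and each smooth proper $X/K_S$, up to isomorphism, fix a system $H(S,X)$ as in Proposition \ref{supply}(a). Give its constituents \emph{level} $S$. From each equivalence class that occurs, choose one atom whose level has the least possible cardinality. Let $I$ be the set of chosen atoms, and $I_S\subset I$ the countable subset of those of level $S$.

For $a\in I$ fix a model $(G_a,\rho_a)$. Let $C_a\subset G_a(\Q_p)$ be the normalizer of an Iwahori subgroup of $G_a^\circ(\Q_p)$. In a simply connected group, Iwahori subgroups are conjugate and self-normalizing \cite{Ti}. So $C_a$ is compact and open, and by (M2) it meets every component. Define
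\[
\Gamma_a=G_a(\Q)\cap C_a,\qquad
\Gamma=\{\sigma\in W:\rho_a(\sigma)\in\Gamma_a\text{ for all }a\in I\},
\]
where $\Gamma_a$ is embedded diagonally in $G_a(\A)$. Then $\Gamma$ is a subgroup of $W$.

\begin{prop}\label{approx}
Let $I_0\subset I$ be finite, and let $\Delta'$ be open in $\Delta$ and normal in $\Gal(K)$. Let $w\in W$ satisfy $\rho_a(w)\in\Gamma_a$ for $a\in I_0$. Then there is $\sigma\in\Gamma\cap w\Delta'$ with $\rho_a(\sigma)=\rho_a(w)$ for $a\in I_0$.
\end{prop}

\begin{proof}
We first show that $N_s$ is large for $G_a$ whenever $a\in I_S$ and $s\in S$. The atom $a$ is subordinate to some $Y/K_S$. Take $Y'$ from Lemma \ref{special}. By minimality of the level, no constituent of $H(S\smallsetminus\{s\},Y')$ is equivalent to $a$. So $\ker\rho_{Y'}$ is large by Lemma \ref{large}(b).

It follows that $\rho_a(N_s)\rho_a(\ker\rho_Y)$ contains a compact open subgroup $O\subset G_a^\circ(\A)$. By (S3), the group $\rho_a(\ker\rho_Y)$ centralizes $O$. Since $O$ normalizes $\rho_a(N_s)$, we get $[O,O]\subset\rho_a(N_s)$. Thus $N_s$ is large.

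Now well-order $I$ so that the cardinality of the level does not decrease and each $I_S$ is an interval of order type at most $\omega$. For $a\in I_S\smallsetminus I_0$ put
\[
N(a)=\Delta'\cap\bigcap_{b\in I_0\text{ or }b<a}\ker\rho_b .
\]
If $b<a$ has level $S'\ne S$, then $S\not\subset S'$, so $\rho_b$ is trivial on $N_s$ for some $s\in S$. Therefore $N(a)$ contains the intersection of $\Delta'$, of the $N_s$ for $s\in S$, and of finitely many $\ker\rho_b$ with $b\ne a$. By Lemma \ref{large}, $N(a)$ is large for $G_a$.

By transfinite recursion we choose $\gamma_a\in\Gamma_a$, with $\gamma_a=\rho_a(w)$ for $a\in I_0$, such that the closed sets
\[
\Omega_a=\{\sigma\in w\Delta':\rho_b(\sigma)=\gamma_b\text{ whenever }b\in I_0\text{ or }b\le a\}
\]
are nonempty. At stage $a$, compactness provides a $\sigma\in w\Delta'$ satisfying the conditions for $b\in I_0$ and for $b<a$. If $a\in I_0$, there is nothing more to do.

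Otherwise, use (M2) to choose $\gamma\in G_a(\Q)$ in the component of $\sigma$. The set $\gamma^{-1}\rho_a(\sigma N(a))$ contains a nonempty open subset of $G_a^\circ(\A)$. The set $\gamma^{-1}C_a$ contains a nonempty open subset of $G_a^\circ(\Q_p)$. By (M3) and strong approximation \cite[Thm.\ 7.12]{PR}, some $n\in G_a^\circ(\Q)$ lies in both. Put $\gamma_a=\gamma n$. Then $\Omega_a$ meets $\sigma N(a)$.

By compactness, the decreasing family $(\Omega_a)$ has a common point, and this point has the required properties.
\end{proof}

\section{Proof of the main theorems}\label{proofs}

\begin{prop}\label{image}
Every smooth proper $X/K$ is expressed by a system that has a model $(G,\rho)$ with
\[
\rho(\Gamma)=\rho(W)\cap\bigl(G(\Q)\cap C\bigr)
\]
for a compact open subgroup $C\subset G(\Q_p)$.
\end{prop}

\begin{proof}
Let $X$ be defined over $K_S$, with $S$ finite. Let $I_0\subset I$ represent the constituents of $H(S,X)$. Take a member of $\fS$ dominating $H(S,X)$ and the $G_a$ for $a\in I_0$, and divide it by the factors killed in $H(S,X)$. The resulting system $G$ still dominates all of them, so it expresses $X$.

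The map
\[
G\to\pi_0(G)\times\prod_{a\in I_0}G_a
\]
is injective and is an isomorphism on neutral components. Give $\pi_0(G)$ its constant $\Q$-structure. Then $G$ is a union of components of the product, and it inherits a model from the $(G_a,\rho_a)$.

Let $C$ be the preimage of $\prod C_a$. The inclusion $\subset$ is the definition of $\Gamma$. The reverse inclusion is Proposition \ref{approx}, with $\Delta'=\ker(\Delta\to\pi_0(G))$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{finite}]
Proposition \ref{approx} with $I_0=\varnothing$ shows that $\Gamma\cap w\Delta$ is dense in $w\Delta$ for every $w\in W$.

Given $X$, take $(G,\rho)$ from Proposition \ref{image}. Let $\sigma\in\Gamma$, and put $\gamma=\rho(\sigma)\in G(\Q)$. By (\ref{express}), for all $\ell\in L$,
\[
\det\bigl(t-\rho^{(q)}_{\ell,X}(\sigma)\bigr)=\prod_j\det\bigl(t-\alpha_j^{\deg\sigma}r_j(\gamma)\bigr).
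\]
The right side lies in $\Qb[t]$ and does not involve $\ell$. The left side lies in $\Z_\ell[t]$. By Lemma \ref{jordan}, the polynomial lies in $\Z[1/p][t]$. This proves Theorem \ref{finite}.

Now let $k$ be algebraically closed, so that $\deg=0$. Put $r=\bigoplus r_j$. Since $\gamma$ lies in the compact group $C$, the eigenvalues of $r(\gamma)$ are integral at $p$. This proves Theorem \ref{main}(a).

The character of $r$ is rational on the Zariski dense subgroup $\rho(\Gamma)\subset G(\Q)$. Hence this character, and with it $\ker r$, is defined over $\Q$. Put $G_X=G/\ker r$. Over $\Qb_\ell$, the representation $r$ identifies $G_X$ with the Zariski closure of $\rho^{(q)}_{\ell,X}(\Gal(K))$. This identification matches Zariski dense sets of $\Q_\ell$-points, so it is defined over $\Q_\ell$.

By Lemma \ref{open} and Proposition \ref{image}, the group $\rho(\Gamma)\cap G^\circ(\Q)$ is a congruence subgroup, of finite index in $\rho(\Gamma)$. The image $\Gamma_X$ of $\rho(\Gamma)$ in $G_X(\Q)$ is therefore arithmetic \cite[Thm.\ 4.1]{PR}. Its closure is the joint image of $\Gal(K)$, because $\Gamma$ is dense. This proves (b).
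\end{proof}

\begin{proof}[Proof of Theorem \ref{rec}]
There is a smooth proper $Y/K$ such that, for every $\ell$, each irreducible subquotient of $\psi_\ell$ occurs in $\rho_{\ell,Y}$. Over a finite separable extension of $K$ this is \cite[Thm.\ 6.6]{BGP}, which rests on work of de Jong and Berthelot. Viewing the resulting scheme over $K$ induces its cohomology, and so gives the assertion over $K$. If $X$ is smooth and proper, take $Y=X$.

Let $(G,\rho)$ be the model for $Y$ from Proposition \ref{image}. Let $K^\sharp$ be the fixed field of $\Delta^\circ$, and put $P_\ell=\psi_\ell(\Delta^\circ)$. Modulo a normal pro-$\ell$ subgroup, $P_\ell$ is a quotient of $\rho_\ell(\Delta^\circ)$. By Lemmas \ref{open} and \ref{product}, the joint image of $\Delta^\circ$ contains $\prod_{\ell\notin\Sigma}P_\ell$ for some finite $\Sigma$.

It follows that $D_\ell\subset K_\ell\cap K^\sharp$ for $\ell\notin\Sigma$. Enlarge $\Sigma$ until each field $K_\ell\cap K^\sharp$, $\ell\notin\Sigma$, occurs for infinitely many primes. Then
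\[
D_\ell=K_\ell\cap K^\sharp,\qquad\Gal(D_\ell)=\psi_\ell^{-1}(P_\ell)\qquad(\ell\notin\Sigma).
\]
Thus $K^{\rm ind}\subset K^\sharp$ and $\psi_\ell(\Gal(K^{\rm ind}))=P_\ell$ for $\ell\notin\Sigma$, which gives independence over $K^{\rm ind}$. Each $D_\ell$ with $\ell\notin\Sigma$ lies in infinitely many $K_{\ell'}$. It therefore lies in any finite extension over which almost all the $K_{\ell'}$ become linearly disjoint. This proves (a).

For (b), the simply connected cover of $G_X^\circ$ is a direct factor of $G^\circ$. For almost all $\ell$, the group $P_\ell$ is the image of a hyperspecial subgroup of this cover. By maximality, that subgroup is the full preimage of $\psi_\ell(\Gal(K))$. After enlarging $\Sigma$, we get $\ker\theta_\ell=\psi_\ell^{-1}(P_\ell)=\Gal(D_\ell)$.

The arithmetic group $\Gamma_X\cap G_X^\circ(\Q)$ is finitely generated, so its image $\Theta$ in the torsion group $H^1(\Q,Z)$ is finite. On the dense subgroup $\Gamma\cap\Gal(K^{\rm conn})$, the continuous map $(\theta_\ell)_{\ell\in L}$ has as its image the localization of $\Theta$. Hence it has the same image on all of $\Gal(K^{\rm conn})$.

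Choose a Galois number field $F$ that splits $Z$ and all classes in $\Theta$, and add its ramified primes to $\Sigma$. A class of $\Theta\subset H^1(F/\Q,Z)$ vanishes at $\ell\notin\Sigma$ exactly when it vanishes on the cyclic group generated by a Frobenius element at $\ell$. So $\ker\theta_\ell$, and hence $D_\ell$, depends only on the Frobenius class of $\ell$ in $F$.
\end{proof}

\begin{rem}
We record the limits of Theorem \ref{main}.
\begin{enumerate}
\item For arbitrary separated $X$ of finite type, the scheme $Y$ in the last proof shows that all eigenvalues of elements of $\Gamma$ on $H^q$ and $H^q_c$ are algebraic units. We do not prove that their multiplicities are independent of $\ell$. For $\sigma=1$ this would be the open problem of the $\ell$-independence of Betti numbers.
\item Rational characters cannot be replaced by representations over $\Q$, by Serre's well-known example. Let $E$ be a supersingular elliptic curve in characteristic $2$, and twist it by a Galois extension of $K$ with quaternion group $Q_8\subset\operatorname{Aut}(E)$. Every dense subgroup acts on $H^1$ through the faithful two-dimensional representation of $Q_8$, which is not real.
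\item There is no analogue over a number field. An element on which all cyclotomic characters take the same rational value has value $\pm1$, and such elements are not dense.
\end{enumerate}
\end{rem}

\end{document}
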